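\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thmnonum}{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dw}{\mathcal{D}^{\omega}_{\sigma}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A closing lemma for free groups acting on the circle]
{A closing lemma for free groups of real analytic
diffeomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

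\begin{abstract}
We prove that any nontrivial word in $k$ diffeomorphisms of the circle
is Morse--Smale for an open and dense set of $k$-tuples. This holds in
the real analytic category and in class $C^r$ for $1\le r\le\infty$.
We deduce that the set of rotation numbers of a generic finitely
generated group is either finite or equal to $\Q/\Z$. In particular,
there are finitely generated nondiscrete groups of real analytic
diffeomorphisms which have no invariant probability measure and no
element of irrational rotation number. This answers a question of
Y. Matsuda in the negative.
\end{abstract}

\maketitle

\section{Introduction}

An orientation-preserving diffeomorphism of the circle $S^1=\R/\Z$ has
a periodic point exactly when its rotation number $\rho$ is rational.
It is called \emph{Morse--Smale} if it has periodic points and all of
them are hyperbolic. The following result is classical (see Chapter I
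of \cite{MS}).

\begin{thmnonum}
For $1\le r\le\infty$, Morse--Smale diffeomorphisms are open and dense
in $\Diff^r_+(S^1)$.
\end{thmnonum}

Its proof rests on monotonicity: an irrational rotation number
increases as soon as the diffeomorphism is pushed forward. We are
concerned with the corresponding statement for all the elements of a
finitely generated group. Here only the generators can be perturbed.
In a word such as a product of commutators, a perturbation pushes
forward at some letters and backward at others, and monotonicity is
lost.

This difficulty is behind an open question on the set $\rho(\Gamma)$
of rotation numbers of a group $\Gamma$. Recall that $\Gamma$ is
\emph{locally nondiscrete} if some sequence of nontrivial elements
tends to the identity in the $C^1$-topology on an open interval.
Y. Matsuda proved the following (see Proposition 4.1 of \cite{Ma}).

\begin{thmnonum}[Matsuda]
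If a subgroup $\Gamma$ of $\Diff^\omega_+(S^1)$ is locally nondiscrete
and preserves no probability measure, then $\rho(\Gamma)$ is infinite.
\end{thmnonum}

A partial converse was obtained later (see Section 1.2 of \cite{AB}).

\begin{thmnonum}[Alvarez, Barrientos, Filimonov, Kleptsyn, Malicet,
Meni\~no, Triestino]
Let $\Gamma$ be a finitely generated subgroup of $\Diff^\omega_+(S^1)$
such that $\rho(\Gamma)$ is infinite. Then $\Gamma$ is minimal. If
$\Gamma$ is also virtually free, then it is locally nondiscrete.
\end{thmnonum}

In $\PSL(2,\R)$, a finitely generated group satisfying the hypotheses
of Matsuda's theorem always has an element of irrational rotation
number. Matsuda asked whether this remains true in
$\Diff^\omega_+(S^1)$ (see Remark 4.3 of \cite{Ma}), and the problem is
recorded as open in \cite{AB}. The smooth actions of Thompson's group
$T$ have $\rho(T)=\Q/\Z$ \cite{GS}, but $T$ has no faithful real
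analytic action.

To state our results we fix some notation. For $1\le r\le\infty$, let
$\D^r$ be the space of lifts to $\R$ of elements of $\Diff^r_+(S^1)$.
For $\sigma>0$, let $E_\sigma$ be the Banach space of real
$1$-periodic functions $X$ with finite norm
$\sum_j|\hat X(j)|e^{\sigma|j|}$, and put
\[
\Dw=\{\id+X \mid X\in E_\sigma,\ DX>-1\}.
\]
Every element of $\Diff^\omega_+(S^1)$ lifts to $\Dw$ for small
$\sigma$. We write $\D$ for any one of the spaces $\D^r$ and $\Dw$.
They are convex Baire spaces, and \emph{generic} means belonging to a
residual set. Let $\F_k$ be the free group on $a_1,\dots,a_k$, where
$k\ge2$. For $f=(f_1,\dots,f_k)\in\D^k$ and $w\in\F_k$, we denote by
$w_f$ the map obtained by substituting $f_s$ for $a_s$. We denote by
$\Gamma_f$ the group of diffeomorphisms of the circle generated by $f$.

The main theorem is a closing lemma for arbitrary words.

\begin{theo}\label{main}
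For every nontrivial $w\in\F_k$, the set of $f\in\D^k$ such that $w_f$
is Morse--Smale is open and dense in $\D^k$.
\end{theo}

We know of no earlier proof even in class $C^2$. The second theorem
says that an infinite set of rotation numbers always forces
bifurcations. It is in the spirit of D. Sullivan's theorem on
structurally stable Kleinian groups \cite{Su}.

\begin{theo}\label{unstable}
Let $f\in\D^k$ be such that $\rho(\Gamma_f)$ is infinite, and let
$\theta\in\R/\Z$. Then every neighborhood of $f$ contains a tuple $g$
with $\theta\in\rho(\Gamma_g)$.
\end{theo}

We can then determine the rotation numbers of a generic group.

\begin{coro}\label{generic}
For generic $f\in\D^k$ we have the following:
\begin{enumerate}
\item $\Gamma_f$ is free of rank $k$ and its nontrivial elements are
Morse--Smale.
\item $\rho(\Gamma_f)$ is either finite or equal to $\Q/\Z$.
\item If $\D=\Dw$, the following are equivalent:
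$\rho(\Gamma_f)=\Q/\Z$; $\Gamma_f$ is locally nondiscrete; $\Gamma_f$
is minimal.
\end{enumerate}
\end{coro}

In particular, the answer to Matsuda's question is negative.

\begin{coro}\label{answer}
There is a free subgroup $\Gamma$ of $\Diff^\omega_+(S^1)$ of rank two
which is nondiscrete in the $C^1$-topology, preserves no probability
measure, and satisfies $\rho(\Gamma)=\Q/\Z$.
\end{coro}

The heart of Theorem \ref{main} is that $\rho(w_f)$ cannot equal an
irrational number $\alpha$ on an open set of tuples. The proof has
three ingredients. The first, given in Section 2, is a quantitative
form of the fact that noncommuting words usually have no common fixed
point. The second, given in Section 3, is analytic continuation in the
parameter. By theorems of J.-C. Yoccoz and E. Risler, it excludes
$\alpha$ unless $\alpha$ has extremely good rational approximations.
The third, given in Section 4, uses such an approximation. We show that
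the contributions of the letters of $w$ must cancel one another, and
that this makes exponentially many words send one point into a few very
short intervals. This contradicts Section 2. The theorems and their
corollaries are proved in Section 5.

\section{Trajectories of words and separated tuples}

We denote the translation number by $\tau$. We write $u$ for $u_f$ when
$f$ is understood, and we use the same letter for a lift and the
induced map of the circle. The letters $C$ and $c$ stand for positive
constants which may change from line to line, and $a\asymp b$ means
$C^{-1}b\le a\le Cb$.

Let $u=a_{s_L}^{\eps_L}\cdots a_{s_1}^{\eps_1}$ be a reduced word,
with $\eps_i=\pm1$. Its \emph{trajectory} from $x$ is given by $x_0=x$
and $x_i=f_{s_i}^{\eps_i}(x_{i-1})$. The $i$-th \emph{step} has
\emph{label} $s_i$ and \emph{source} $y_i$, where $y_i=x_{i-1}$ if
$\eps_i=1$ and $y_i=x_i$ if $\eps_i=-1$. For a tuple
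$X=(X_1,\dots,X_k)$ of periodic functions, let $\partial_Xu$ be the
derivative of $u_{f+tX}$ at $t=0$. The chain rule gives
\begin{equation}\label{var}
\frac{\partial_Xu(x)}{Du(x)}=\sum_{i=1}^L\eps_i\,b_i\,X_{s_i}(y_i),
\qquad b_i=\Bigl(Df_{s_i}(y_i)\,\frac{dy_i}{dx}\Bigr)^{-1}>0 .
\end{equation}
We call a nonzero tuple \emph{elementary of degree $j$} if one
component is $\cos2\pi jx$ or $\sin2\pi jx$ and the others vanish.

\begin{defi}
Put $\eta(\ell)=\exp(-\exp((\log\ell)^3))$. A tuple $f$ is
\emph{separated} if the following holds for all large $\ell$. Whenever
two words of length at most $\ell$ both move the same point of the
circle by at most $\eta(\ell)$, they commute in $\F_k$.
\end{defi}

For a separated tuple, the stabilizer in $\F_k$ of every point of the
circle is cyclic, possibly trivial.

\begin{prop}\label{sep}
Separated tuples are dense in $(\Dw)^k$.
\end{prop}

Estimates of a similar kind were proved by V. Kaloshin and
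I. Rodnianski for words in $\mathrm{SO}(3)$ \cite{KR}, and by Kaloshin
and B. Hunt for periodic orbits \cite{KH}. We borrow from \cite{KH} the
use of interpolation polynomials, and we combine it with the foldings
of J. Stallings \cite{St}.

\begin{proof}
Fix $f$ and a small $r>0$. We add to $f$ a random combination of the
elementary tuples. The coefficients are independent, and those of
degree $j$ are uniform in $[-re^{-2\sigma j},re^{-2\sigma j}]$. All
words below are evaluated at the resulting tuple $g$, and constants
depend only on $f,k,\sigma,r$. It suffices to show that $g$ is
separated with positive probability.

\medskip\noindent
Step 1. For $L\ge1$ and $\gamma>0$, let $\mathcal B(L,\gamma)$ be the
following event. There are words $u_0,u_1,u_2$ of length at most $L$,
integers $p_1,p_2$ and a point $x\in[0,1]$ such that
\[
\Phi=(\Phi_1,\Phi_2)=\bigl(u_1(x)-x-p_1,\ u_2u_0(x)-u_0(x)-p_2\bigr)
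\]
satisfies $|\Phi|\le\gamma^{49L}$, and the Jacobian of $\Phi$ with
respect to some two coefficients of degree at most $3L$ has modulus at
least $\gamma^{13L}$. We show that
\begin{equation}\label{prob}
\mathbb P(\mathcal B(L,\gamma))\le\gamma
\end{equation}
whenever $\gamma$ is smaller than a constant independent of $L$.

The first and second derivatives of $\Phi$ in $x$ and in the two
coefficients are bounded by $C^L$. Hence we may take $x$ in a grid of
mesh $\gamma^{49L}$, if we relax the two bounds to $C^L\gamma^{49L}$
and $\gamma^{13L}/2$. There are then at most $C^L\gamma^{-49L}$ choices
of words, integers, point and pair of coefficients. Fix one choice and
freeze all the other coefficients. The two remaining ones range over a
rectangle of area at least $C^{-L}$. Cut it into at most
$C\gamma^{-30L}$ rectangles of diameter at most $\gamma^{15L}$. If the
Jacobian has modulus at least $\gamma^{13L}/2$ somewhere in a small
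rectangle, then on that rectangle $\Phi$ is injective and its Jacobian
has modulus at least $\gamma^{13L}/4$. The total probability is
therefore at most $C^L\gamma^{(98-13-30-49)L}=C^L\gamma^{6L}$. This
proves \eqref{prob}.

\medskip\noindent
Step 2. By a graph we mean a finite connected graph whose edges are
oriented and labelled by $1,\dots,k$. Its rank is that of its
fundamental group. It is \emph{folded} if distinct edges with the same
label have distinct origins and distinct ends. A
\emph{$\delta$-realization} is a map $p$ from the vertices to $S^1$
such that $\dist(g_s(p(v)),p(v'))\le\delta$ for each edge from $v$ to
$v'$ with label $s$.

Take a $\delta$-realization of a graph with at most $L$ edges, and let
$\gamma\ge\delta$. The \emph{$\gamma$-quotient} is obtained by
identifying any two vertices whose images are within $\gamma$, and then
folding. It has a $C^L\gamma$-realization. Indeed, the first operation
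creates an error of at most $CL\gamma$, and each of the at most $L$
folds multiplies the error by at most a constant.

Fix a small $\delta_0>0$. For $L\ge1$ define inductively
\[
L'=\lfloor 5L/6\rfloor,\qquad \gamma_2=\delta_{L'}^{2L},\qquad
\gamma_1=\gamma_2^{51L},\qquad \delta_L=\gamma_1^{50L}.
\]
Then $\log\log(1/\delta_L)=O((\log L)^2)$. Let $\mathcal A_L$ be the
event that some folded graph of rank at least two with at most $L$
edges has a $\delta_L$-realization. The event $\mathcal A_0$ is empty.

\begin{claim}
$\mathcal A_L\setminus\mathcal A_{L'}\subset
\mathcal B(L,\gamma_1)\cup\mathcal B(L,\gamma_2)$.
\end{claim}

Assume the claim for the moment. By \eqref{prob}, the probability that
some $\mathcal A_L$ occurs is at most $\sum_{L\ge1}2\delta_0^{2L}<1$.
Suppose that none occurs, and that two noncommuting words of length at
most $\ell$ move a point by at most $\eta(\ell)$. Folding the wedge of
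the two corresponding loops gives a folded graph of rank at least two,
with at most $2\ell$ edges and a $C^\ell\eta(\ell)$-realization. For
large $\ell$ this is impossible, because
$C^\ell\eta(\ell)\le\delta_{2\ell}$. Hence $g$ is separated.

\medskip\noindent
Step 3. We prove the claim. Suppose that $\mathcal A_{L'}$ fails and
that $\Delta_0$ is a graph as in $\mathcal A_L$. Passing to a subgraph,
we assume that $\Delta_0$ has rank two and no vertex of degree one. For
$i=1,2$, let $\Delta_i$ be the $\gamma_i$-quotient of $\Delta_{i-1}$,
formed from a $\gamma_i^{50L}$-realization of $\Delta_{i-1}$. This is
possible because $C^L\gamma_1\le\gamma_2^{50L}$. Since
$C^L\gamma_2\le\delta_{L'}$, all three graphs have
$\delta_{L'}$-realizations.

The quotient maps are onto and locally injective, so they are injective
on fundamental groups. Thus $\Delta_1$ and $\Delta_2$ have rank at
least two and no vertex of degree one. Their rank is exactly two.
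Otherwise one of them would contain a subgraph of rank three made of at
most six arcs. Deleting the longest arc would leave a component of rank
at least two with at most $L'$ edges, and $\mathcal A_{L'}$ would hold.

Since $\mathcal A_{L'}$ fails, $\Delta_2$ has more than $L/2$ edges. So
some edge of $\Delta_2$ has a single preimage in $\Delta_0$, and hence
also in $\Delta_1$. If the single preimage of an edge is nonseparating,
then so is the edge, because some closed path crosses it exactly once.
It follows that for one of the two quotient maps, say
$\pi:\Delta\to\Delta'$ with parameter $\gamma$, there is an edge $e$ of
$\Delta'$ with a single preimage $\tilde e$ such that $e$ and
$\tilde e$ are both separating or both nonseparating.

We now find simple cycles $c_1,c_2$ in $\Delta$, a simple and possibly
trivial path $c_0$ from $c_1$ to $c_2$, and edges $e_1,e_2$ of
$\Delta'$ with the following properties:
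\begin{itemize}
\item for $i=1,2$, the path $\pi(c_i)$ crosses $e_i$, and always in the
same direction;
\item $\pi(c_0)$ and $\pi(c_1)$ do not cross $e_2$.
\end{itemize}
In the nonseparating case, let $c_1$ be the cycle of
$\Delta-\tilde e$. It covers the cycle of $\Delta'-e$, on which we pick
$e_1$. We take $c_2$ through $\tilde e$, we put $e_2=e$, and we take
$c_0$ in $\Delta-\tilde e$. In the separating case, each graph consists
of two disjoint cycles joined by an arc. The cycles $c_1,c_2$ of
$\Delta$ cover the two cycles of $\Delta'$, on which we pick $e_1,e_2$.
By local injectivity, the image of the arc $c_0$ of $\Delta$ both
begins and ends by running through the arc of $\Delta'$. It crosses $e$
only once, so it equals that arc.

Base $c_1$ and $c_2$ at the ends of $c_0$, and let $u_i$ be the word
read along $c_i$. Let $x$ be the image of the initial vertex of $c_0$.
The trajectories of $u_0$ and $u_1$ from $x$, and of $u_2$ from
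$u_0(x)$, stay within $C^L\gamma^{50L}$ of the realization. Hence
$|\Phi|\le\gamma^{49L}$ for suitable $p_1,p_2$.

For $i=1,2$, let $X^i$ be the tuple whose only nonzero component is
indexed by the label of $e_i$ and equals $\prod_z\sin^2\pi(y-z)$. Here
$z$ runs over the sources of those steps of the three trajectories
which have this label and do not lie over $e_i$. This trigonometric
polynomial has degree at most $3L$ and takes values in $[0,1]$. By the
definition of the $\gamma$-quotient, the source of a step over $e_i$ is
at distance at least $\gamma/2$ from every such $z$. The polynomial is
therefore at least $\gamma^{6L}$ at that source. Now \eqref{var} gives
\[
\partial_{X^2}\Phi_1=0,\qquad \partial_{X^2}u_0(x)=0,\qquad
|\partial_{X^i}\Phi_i|\ge C^{-L}\gamma^{6L}\quad(i=1,2).
\]
Expanding $\det(\partial_{X^j}\Phi_i)$ in elementary tuples, we find
two coefficients for which the Jacobian has modulus at least
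$\gamma^{13L}$. This proves the claim and the proposition.
\end{proof}

Separation will be used through the following lemma.

\begin{lemm}\label{trap}
Let $f$ be separated and let $w\ne1$ be cyclically reduced. Let $H$ be
a finite set of words, none of which commutes with $w$, and let
$A\ge1$. There are $B$ and $r_0$ with the following property. Suppose
that $\psi:S^1\to(0,\infty)$ satisfies
\begin{equation}\label{psi}
\psi(w(y))\le A\psi(y),\qquad \min_{h\in H}\psi(h(y))\le A\psi(y)
\qquad(y\in S^1).
\end{equation}
Then for every $x$ and every integer $r\ge r_0$, the set
$\{\psi\le B^r\psi(x)\}$ cannot be covered by $2^{r/2}$ or fewer
intervals of length $\eta(Br)$.
\end{lemm}

\begin{proof}
Let $P$ be the projection of the Cayley tree of $\F_k$ to the axis of
$w$. We identify the axis with $\R$ so that $P(1)=0$ and
$P(wv)=P(v)+|w|$. For $h\in H$, the axis and its image under $h$ have
no common end. Hence there is an integer $N\ge1$ such that, for all
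$h\in H$, we have $|P(h^{-1}v)|\le N$ whenever $v=1$ or $|P(v)|\ge N$.

For each $y$ choose an element of $H$ attaining the minimum in
\eqref{psi}. To a sequence $(n_1,\dots,n_r)\in\{3N,6N\}^r$ we associate
the word $g=h_rw^{n_r}\cdots h_1w^{n_1}$, where $h_i$ is the element
chosen for the point $w^{n_i}h_{i-1}\cdots h_1w^{n_1}(x)$. Descending
induction on $i$ gives
\[
\bigl|P(w^{-n_i}h_i^{-1}\cdots w^{-n_r}h_r^{-1})+n_i|w|\bigr|\le N .
\]
So $g$ determines $n_1$, then $h_1$, then $n_2$, and so on. We obtain
$2^r$ distinct words of length at most $\ell=Cr$, and they satisfy
$\psi(g(x))\le A^{(6N+1)r}\psi(x)$.

Suppose that some of them, $g_1,\dots,g_p$, send $x$ into one interval
of length $\eta(3\ell)$. For large $r$, the words $g_1^{-1}g_i$ move
$x$ by at most $C^\ell\eta(3\ell)\le\eta(2\ell)$. They therefore lie in
a cyclic subgroup, and $p\le4\ell+1$. The lemma follows, since
$2^{r/2}(4\ell+1)<2^r$ for large $r$.
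\end{proof}

\section{Diffeomorphisms with irrational rotation number}

Let $\alpha$ be irrational, with convergents $p_n/q_n$, and put
$\beta_n=|q_n\alpha-p_n|$. Then $1/(2q_{n+1})<\beta_n<1/q_{n+1}$. Let
$\alpha_0$ be the fractional part of $\alpha$, and $\alpha_{n+1}$ that
of $1/\alpha_n$. We put
\[
d_n=\log(1/\alpha_n),\qquad \Lambda_n=d_0+\dots+d_{n-1},\qquad
B_n=\sum_{i\ge n}e^{\Lambda_n-\Lambda_i}d_i .
\]
We have $|\Lambda_n-\log q_n|\le\log2$ and
$\Lambda_{n+2}\ge\Lambda_n+\log2$. The number $\alpha$ is a
\emph{Brjuno number} if $B_0<\infty$. It satisfies \emph{condition
$\mathcal H$} if in addition, for every $n_0$, the sequence
\[
R_{n_0}=0,\qquad R_{n+1}=
\begin{cases}
e^{d_n}(R_n-d_n+1)&\text{if }R_n\ge d_n,\\
e^{R_n}&\text{if }R_n\le d_n
\end{cases}
\]
satisfies $R_n\ge B_n$ for some $n\ge n_0$. We quote two theorems. For
the first, see \cite{Yo} or the survey \cite{EFK}. For the second, see
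\cite{Ri}; the form used here is stated in Section 1.2 of \cite{GY}.

\begin{thmnonum}[Yoccoz]
A real analytic diffeomorphism of the circle whose rotation number
satisfies condition $\mathcal H$ is analytically conjugate to a
rotation.
\end{thmnonum}

\begin{thmnonum}[Risler]
Let $\alpha$ be a Brjuno number and let $\delta>0$. Consider the affine
Banach space of maps $\id+Y$, where $Y$ is real on $\R$, $1$-periodic,
holomorphic on $|\im z|<\delta$ and continuous up to the boundary. Near
$\id+\alpha$, the maps with translation number $\alpha$ form an
analytic submanifold of codimension one.
\end{thmnonum}

\begin{prop}\label{cont}
Assume that $\log\log q_{n+1}\le(\log\log q_n)^4$ for all large $n$.
Let $F_t$, $0\le t\le1$, be lifts of circle diffeomorphisms, real
analytic in $(t,x)$. If $\tau(F_t)=\alpha$ for all small $t$, then
$\tau(F_t)=\alpha$ for all $t$.
\end{prop}

\begin{proof}
We first check condition $\mathcal H$. Put $\Psi(x)=\exp((\log x)^5)$.
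For large $n$ we have $d_n\le\Lambda_{n+1}\le\Psi(\Lambda_n)$. Since
$e^{-x/2}\Psi(x)$ is eventually decreasing, it follows that
$B_n\le C\Psi(\Lambda_n)$. In particular $\alpha$ is a Brjuno number.
Suppose that $R_n<B_n$ for all $n\ge n_0$. Then for large $n$,
\begin{equation}\label{RL}
\log R_n\le2(\log\Lambda_n)^5 .
\end{equation}
We always have $R_{n+1}\ge R_n+1$. Call a large index $n$ exceptional
if $d_n>\sqrt{R_n}$. For such an index, $R_{n+1}\ge\exp\sqrt{R_n}$. For
any other large index, $\log R_{n+1}\ge\log R_n+d_n/2$. By \eqref{RL}
there are infinitely many exceptional indices $n_1<n_2<\cdots$, and
\[
\Lambda_{n_{i+1}}-\Lambda_{n_i+1}\le2\log R_{n_{i+1}}
\le\Lambda_{n_{i+1}}/2 .
\]
Hence $\Lambda_{n_{i+1}}\le2\Psi(\Lambda_{n_i})$. This gives
$\log\log\Lambda_{n_i}=O(6^i)$, and then $\log\log R_{n_i}=O(6^i)$ by
\eqref{RL}. But $R_{n_{i+1}}\ge\exp\sqrt{R_{n_i}}$, so $R_{n_i}$ grows
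faster than any fixed iterate of the exponential. This contradiction
proves condition $\mathcal H$.

Let $[0,t_*]$ be the maximal interval on which $\tau(F_t)=\alpha$, and
suppose that $t_*<1$. By Yoccoz's theorem, we may conjugate the family
so that $F_{t_*}=\id+\alpha$. For small $\delta$, the analytic curve
$F_t$ lies in Risler's submanifold for $t$ slightly smaller than $t_*$.
It then lies there for $t$ slightly larger as well, a contradiction.
\end{proof}

We now fix $f\in(\Dw)^k$ and a word $w$ such that $F=w_f$ has
translation number $\alpha$. Constants will not depend on $n$. Let
$I_n(x)$ be the closed interval with endpoints $x$ and
$F^{q_n}(x)-p_n$, and let $m_n(x)$ be its length. We use the following
facts from Denjoy theory (see \cite{He} or \cite{MS}).
\begin{itemize}
\item The invariant probability measure gives mass $\beta_n$ to
$I_n(x)$, and the mean of $m_n$ for this measure is $\beta_n$.
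\item The intervals $I_n(F^j(x))$ with $0\le j<q_{n+1}$ have disjoint
interiors in the circle. Those with $0\le j<2q_{n+1}$ cover the circle.
\item We have $DF^{q_n}\asymp1$. For $y\in I_n(x)$ and
$0\le j\le2q_{n+1}$,
\begin{equation}\label{denjoy}
m_n(y)\asymp m_n(x),\qquad DF^j(y)\asymp m_n(F^j(x))/m_n(x).
\end{equation}
\end{itemize}
In particular,
\begin{equation}\label{sum}
\sum_{j<q_n}DF^j(x)\le C/m_{n-1}(x).
\end{equation}

\begin{lemm}\label{real}
For large $n$ we have $m_{n-1}\ge q_n^{-C}$, and
$q_n^{-C}\le DF^j\le q_n^C$ for $0\le j\le2q_n$.
\end{lemm}

\begin{proof}
Put $\mu_n=\min m_n$. We claim that
$\mu_{n-1}/\mu_n\le C(\beta_{n-1}/\beta_n)^2$. We may assume
$\mu_n\le\mu_{n-1}$. The chain rule and \eqref{sum} give
$|D^2m_n|\le C/\mu_{n-1}$. Hence $m_n\le C\mu_n$ on the interval of
length $\sqrt{\mu_n\mu_{n-1}}$ centered at a minimum point. This
interval contains at least $c\sqrt{\mu_{n-1}/\mu_n}-1$ nonoverlapping
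intervals $I_n(y)$. Its length is at most $\mu_{n-1}$, so its mass is
at most $\beta_{n-1}$. The claim follows. Multiplying these
inequalities gives $\mu_{n-1}\ge c^n\beta_{n-1}^2\ge q_n^{-C}$. The
second assertion now follows from \eqref{denjoy}.
\end{proof}

\begin{lemm}\label{complex}
Let $K\ge1$ and let $X$ be elementary of degree at most $K$. For large
$n$, the function
\[
W_t(z)=(w_{f+tX})^{q_n}(z)-p_n-z
\]
extends holomorphically, with $|W_t|\le2$, to each of the following
sets. The constants do not depend on $K$ or $X$.
\begin{enumerate}
\item $t=0$ and $|z-x|\le c\,m_{n-1}(x)$, for any $x\in\R$.
\item $|\im z|\le q_n^{-C}/K$ and $|t|\le q_n^{-C}/K$.
\end{enumerate}
\end{lemm}

\begin{proof}
The map $F_t=w_{f+tX}$ is holomorphic for $|\im z|,|t|\le c/K$, and
$|F_t-F|\le C|t|$ there. For $t=0$ it is holomorphic on a fixed strip.
Put $e_j=(F_t^j(z)-F^j(x))/DF^j(x)$. As long as the orbit remains in
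the relevant strip,
\[
|e_{j+1}-e_j|\le C\,DF^j(x)\,|e_j|^2+C|t|/DF^j(x).
\]
By Lemma \ref{real}, the sum of the last terms over $j<q_n$ is at most
$q_n^{C'}|t|$. Put $r=|z-x|+q_n^{C'}|t|$. If $r\le c\,m_{n-1}(x)$, then
\eqref{sum} and induction give $|e_j|\le2r$ for $j\le q_n$. In the
first case this keeps the orbit in the strip by \eqref{sum}. In the
second case we take $x=\operatorname{Re}z$ and use Lemma \ref{real}.
Finally, $|W_t(z)|\le m_n(x)+Cr\le2$.
\end{proof}

We also need a standard estimate of Cartan type.

\begin{lemm}\label{cartan}
For each $c>0$ there is $C$ with the following property. Let $\phi$ be
holomorphic on the complex $c$-neighborhood of $[0,1]$, with
$|\phi|\le2$ and $|\phi(0)|\ge e^{-N}$, where $N\ge1$. Then for every
$S>0$, the set of $x\in[0,1]$ with $|\phi(x)|\le e^{-S}$ is covered by
at most $CN$ intervals of length $Ce^{-S/(CN)}$.
\end{lemm}

\begin{proof}
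Map the neighborhood conformally to the unit disc, fixing $0$. Choose a
smaller open disc centered at $0$ which contains the image of $[0,1]$.
By Jensen's formula it contains at most $CN$ zeros $z_i$. Dividing by
their Blaschke factors and applying Harnack's inequality, we get
$|\phi(z)|\ge e^{-CN}\prod|z-z_i|$ on the image of $[0,1]$. If $S>CN$,
every point of the set is therefore within $e^{1-S/(CN)}$ of a zero.
If $S\le CN$ there is nothing to prove.
\end{proof}

\section{Words with a locally constant rotation number}

This section contains the main step.

\begin{prop}\label{plateau}
For $w\in\F_k$, the function $f\mapsto\tau(w_f)$ is not equal to an
irrational constant on any nonempty open subset of $(\Dw)^k$.
\end{prop}

\begin{proof}
Suppose that it equals an irrational number $\alpha$ on a nonempty open
set $U$. We may assume that $w$ is cyclically reduced and is not a
proper power. By Proposition \ref{sep}, we can fix a separated tuple
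$f\in U$. We use the notation of Section 3 for $F=w_f$.

Along the segment from $f$ to $(\id,\dots,\id)$, the translation number
of $w$ equals $\alpha$ at first and equals $0$ at the end. By
Proposition \ref{cont}, there are infinitely many $n$ with
$\log\log q_{n+1}>(\log\log q_n)^4$. We consider only large $n$ of this
kind, and we write
\[
q=q_n,\qquad Q=q_{n+1},\qquad \lambda=\sqrt{\log Q}.
\]
Then
\begin{equation}\label{scale}
(\log\log q)^3=o(\log\lambda),\qquad\text{and in particular}\qquad
\log q=o(\lambda).
\end{equation}

Let $s_j$ and $\eps_j$ be the labels and signs of the letters of $w$.
Let $h_j$ be the word, formed by the first $j-1$ or $j$ steps of $w$,
which sends a starting point to the source of the $j$-th step. Put
\[
H=\{h_j^{-1}h_1\mid 1\le j\le|w|,\ s_j=s_1,\ \eps_j=-\eps_1\}.
\]
Since $w$ is cyclically reduced, each element of $H$ is conjugate to a
nontrivial word shorter than $w$. It is therefore not a power of $w$,
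and it does not commute with $w$.

\begin{claim}
There are constants $A,C,c$ such that, for each of our indices $n$,
there exist a positive function $\psi$ satisfying \eqref{psi} and a
point $x$ for which the set $\{\psi\le e^{c\lambda}\psi(x)\}$ is
covered by at most $Cq\lambda$ intervals of length $e^{-c\lambda}$.
\end{claim}

The claim leads to a contradiction. Indeed, let
$r=\lceil2\log_2(Cq\lambda)\rceil$ and let $B$ be given by Lemma
\ref{trap}. By \eqref{scale} we have $r=o(\lambda)$ and
$(\log Br)^3=o(\log\lambda)$. So $B^r\le e^{c\lambda}$ and
$\eta(Br)\ge e^{-c\lambda}$ for large $n$, which is impossible by that
lemma.

We prove the claim in two cases, according to the size of
$M=\max m_n$.

\medskip\noindent
Case 1. $M\ge e^{-\lambda}$.

We take $\psi=m_n$. The first inequality in \eqref{psi} is clear. For
the second we use a measure of the kind studied by R. Douady and Yoccoz
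\cite{DY}. Consider the linear space of functions
\[
\frac{\partial_Xw+Z\circ F}{DF}-Z,
\qquad X\in E_\sigma^k,\quad Z\in C^\infty(S^1).
\]
None of them is everywhere positive. Otherwise we would have
\[
(\id+tZ)\circ w_{f+tX}\circ(\id+tZ)^{-1}>F
\]
for small $t>0$. Since $\alpha$ is irrational, this would give
$\tau(w_{f+tX})>\alpha$. By the Hahn--Banach theorem, some probability
measure $\nu$ annihilates the whole space. Taking $X=0$, and then $Z=0$
and using \eqref{var}, we obtain
\begin{equation}\label{nu}
\nu(F^j(J))=\int_J\frac{d\nu}{DF^j},\qquad
\sum_{j:\,s_j=s_1}\eps_j\,(h_j)_*(b_j\nu)=0,
\end{equation}
where $J$ is any interval.

Put $\kappa(y)=m_n(y)\,\nu(I_n(y))$. By \eqref{denjoy} and the first
identity, $\kappa(F^j(y))\asymp\kappa(y)$ for $0\le j\le2q_{n+1}$.
Every point $y'$ lies in some $I_n(F^j(y))$ with $j<2q_{n+1}$. The
interval $I_n(y')$ is then contained in the union of this interval and
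its image under $F^{q}$. Hence $\kappa$ is positive and
\begin{equation}\label{kappa}
\kappa(y')\asymp\kappa(y)\qquad\text{for all }y,y'.
\end{equation}
Evaluating the second identity of \eqref{nu} on $h_1(I_n(y))$, we find
$h\in H$ with
\[
\nu(h(I_n(y)))\ge c\,\nu(I_n(y)).
\]
The intervals $h(I_n(y))$ and $I_n(h(y))$ start at the same point and
lie on the same side of it. If the first contains the second, then
$m_n(h(y))\le Cm_n(y)$. Otherwise $\nu(I_n(h(y)))\ge c\,\nu(I_n(y))$,
and \eqref{kappa} gives the same conclusion. This proves \eqref{psi}.

Let $x$ and $x^*$ be minimum and maximum points of $m_n$. We have
$m_n(x)\le\beta_n\le e^{-\lambda^2}$, so it suffices to cover the set
$\{m_n\le e^{-\lambda^2/2}\}$. The intervals $J_j=I_{n-1}(F^j(x^*))$
with $0\le j<2q$ cover the circle. By Lemma \ref{complex} and
\eqref{denjoy}, the function $W_0=\pm m_n$ is holomorphic and bounded
by $2$ on the $c|J_j|$-neighborhood of $J_j$. By Lemma \ref{real},
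\[
m_n(F^j(x^*))\ge q^{-C}M\ge e^{-2\lambda}.
\]
We rescale each $J_j$ and apply Lemma \ref{cartan} with $N=2\lambda$
and $S=\lambda^2/2$. This proves the claim in Case 1.

\medskip\noindent
Case 2. $M<e^{-\lambda}$.

Put $K=\lfloor e^{\lambda/100}\rfloor$. Then
\[
M\le K^{-100},\qquad q=K^{o(1)},\qquad \log Q=K^{o(1)}.
\]
We shall find one point $x$ such that
\begin{equation}\label{crit}
|\partial_X(w^q)(x)|\le K^{-30}
\quad\text{for every elementary $X$ of degree at most $K$.}
\end{equation}
We assume that $W_0>0$ on $\R$; the other sign is treated
symmetrically.

Fix such an $X$. By Lemma \ref{complex}, $|W_t|\le2$ for
$|\im z|,|t|\le K^{-2}$, and so $|W_t-W_0|\le4K^2|t|$ there. The three
lines theorem gives $|W_0|\le\sqrt{2M}$ for $|\im z|\le K^{-2}/2$.
Hence
\[
|W_t(z)|\le K^{-7}\qquad\text{for }|\im z|\le K^{-2}/2,\ |t|\le K^{-10}.
\]

We first approximate $\id+W_t$ by the time-one map of a vector field.
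This is A. Neishtadt's averaging \cite{Ne}, carried out with an
interpolating vector field as in \cite{GV}. For a complex number
$\zeta$ with $|\zeta|\le3$, put
\[
\nabla\phi=\phi\circ(\id+\zeta W_t)-\phi
=\zeta W_t\int_0^1D\phi\circ(\id+s\zeta W_t)\,ds .
\]
We apply Cauchy's estimate repeatedly, narrowing the strip by
$K^{-4}/4$ each time. For $j\le K^2$ this shows that, on
$|\im z|\le K^{-2}/4$, the function $\nabla^j\id$ is the product of
$\zeta W_t$ and a holomorphic function bounded by $K^{-2(j-1)}$.
Therefore
\[
V=\sum_{j=1}^{K^2}\frac{(-1)^{j-1}}{j}\nabla^j\id
=\zeta W_t\,(1+\vartheta),\qquad|\vartheta|\le\tfrac12,
\]
where $\vartheta$ is holomorphic in $(z,t,\zeta)$. On formal power
series in $\zeta$, the operator $1+\nabla$ is an algebra automorphism.
Its logarithm is thus a formal vector field whose time-one map is
$\id+\zeta W_t$. This formal field agrees with $V$ up to order $K^2$ in
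$\zeta$. Consequently, at a real point, the difference between
$\id+\zeta W_t$ and the time-one map of $V$ vanishes to order $K^2$ at
$\zeta=0$. It is holomorphic and bounded by $1$ for $|\zeta|\le3$. By
the Schwarz lemma, it is at most $3^{-K^2}$ at $\zeta=1$. From now on
we take $\zeta=1$ and write $V_t$ for the vector field.

Lemma \ref{real}, applied at the index $n+1$, gives $W_0\ge Q^{-C}$ on
$\R$. So $|V_t|\ge Q^{-C}$ on $\R$ for $t$ in a complex disc of radius
$Q^{-C'}$. On this disc the function
\[
T(t)=\int_0^1\frac{dy}{V_t(y)}
\]
is holomorphic and bounded by $Q^C$. For real $t$, the coordinate
$\int dy/V_t$ turns the translation by $1$ into the translation by
$T(t)$. It turns $\id+W_t$ into a map within $3^{-K^2}Q^C$ of the
translation by $1$. Hence
\[
|\tau(\id+W_t)\,T(t)-1|\le3^{-K^2}Q^C .
\]
Put $t_0=e^{-2\sigma K}$. This is smaller than any fixed power of
$1/Q$, and $f\pm t_0X\in U$. For $t=0,\pm t_0$ we therefore have
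$\tau(\id+W_t)=\beta_n>1/(2Q)$. Taking the second difference of $T$ at
these three points, we obtain
\[
|T''(0)|\le Q^C\bigl(3^{-K^2}t_0^{-2}+t_0^2\bigr)\le1 .
\]
If dots denote derivatives in $t$ at $t=0$, this gives
\[
\int_0^1\frac{2\dot V^2-V_0\ddot V}{V_0^3}\,dy\le1 .
\]
The function $V_0$ does not depend on $X$ and satisfies $0<V_0\le2M$.
Cauchy's estimate gives $|\ddot V|\le K^{20}$ and
$|\dot\vartheta|\le K^{10}$. We sum the last inequality over the
$k(2K+1)$ choices of $X$. At some point $x$ the sum of the integrands
is at most $k(2K+1)$, and there
\[
\sum_X\dot V(x)^2\le CMK^{21}\le K^{-78}.
\]
Since $\dot V=\dot W(1+\vartheta)+W_0\dot\vartheta$ and
$\dot W=\partial_X(w^q)$, this proves \eqref{crit}.

Consider the trajectory of $w^q$ from $x$. By \eqref{var} and Lemma
\ref{real},
\[
\partial_X(w^q)(x)=\sum_{i=1}^{q|w|}\eps_ic_iX_{s_i}(y_i),
\qquad q^{-C}\le c_i\le q^C .
\]
Fix $i$. Let $X$ have the component $\cos^{2K}\pi(y-y_i)$ at the index
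$s_i$, and let its other components vanish. Then $X$ has degree $K$, so
the sum has modulus at most $K^{-28}$ by \eqref{crit}. This component
is nonnegative, equals $1$ at $y_i$, and is at most $e^{-\sqrt K}$ at
distance $K^{-1/4}$ or more from $y_i$. Since $q=K^{o(1)}$, there must
be an index $j$ with
\[
s_j=s_i,\qquad\eps_j=-\eps_i,\qquad\dist(y_i,y_j)\le K^{-1/4}.
\]

We apply this to the first step of each of the $q$ copies of $w$. Put
$O=\{F^l(x)\mid0\le l<q\}\subset S^1$. Then each point of $O$ is sent
within $CK^{-1/4}$ of $O$ by some element of $H$. It is also sent
within $M$ of $O$ by $F$. It follows that
\[
\psi=\dist(\cdot,O)+K^{-1/4}
\]
satisfies \eqref{psi} with $A$ independent of $n$. The set
$\{\psi\le K^{1/8}\psi(x)\}$ is covered by $q$ intervals of length
$2K^{-1/8}$. This proves the claim in Case 2, and the proposition
follows.
\end{proof}

\section{Proofs of the theorems and their corollaries}

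We first show that intermediate rational values are taken on open sets.

\begin{lemm}\label{lock}
Let $U\subset\D^k$ be open and convex. Suppose that
$\tau(w_f)<p/q<\tau(w_g)$ for some $f,g\in U$, where $q\ge1$. Then
$\tau(w)=p/q$ on a nonempty open subset of $U$.
\end{lemm}

\begin{proof}
By approximation, we may assume that $f$ and $g$ lie in the finite
dimensional convex set $U'$ of tuples in $U$ which differ from the
identity by trigonometric polynomials of degree at most $d$. We take
$d\ge2q|w|$. Let $Z\subset U'$ be the set on which $w^q-p=\id$.

At a point of $Z$, let $u$ be a shortest nontrivial word which acts
trivially on the circle. It is cyclically reduced. By analyticity, each
of its proper nonempty subwords has finitely many fixed points. So
there are $x$ and $y$ such that no two steps in the trajectories of $u$
from $x$ and $y$ have the same label and source. By \eqref{var} and
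interpolation, the map $(u(x),u(y)):U'\to\R^2$ is a submersion at this
point. Hence $Z$ is covered by countably many submanifolds of
codimension two, and $U'\setminus Z$ is connected.

The set $U'\setminus Z$ is the union of two nonempty open sets: the one
where $w^q-p-\id$ takes a positive value, and the one where it takes a
negative value. They must meet. Near a common point this function
changes sign, so $\tau(w)=p/q$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Openness is clear. Since $\Dw$ embeds continuously and densely in
$\D^r$, it suffices to prove density for $\Dw$. We may assume that $w$
is cyclically reduced and is not a proper power. By Proposition
\ref{plateau} and Lemma \ref{lock}, every nonempty open set contains a
nonempty open set $U$ on which $\tau(w)$ is a constant $p/q$, written
in lowest terms. Choose a separated tuple $f\in U$.

Let $x$ be a periodic point of $w_f$. The first $q|w|$ points of the
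trajectory of $w^q$ from $x$ are distinct in the circle. Otherwise one
of them would be fixed by a nontrivial word of length less than $q|w|$,
and also by $v^q$ for a cyclic permutation $v$ of $w$. The two words
would commute, so the first would be $v^l$ with $0<|l|<q$. This is
impossible, because all periodic points of $v_f$ have period $q$.

By \eqref{var}, we then have $\partial_X(w^q)(x)\ne0$ for some tuple
$X$ of trigonometric polynomials of degree at most $q|w|$. By
compactness, $0$ is a regular value of
\[
(X,x)\mapsto(w_{f+X})^q(x)-p-x
\]
for $X$ in a small ball of this finite dimensional space. By Sard's
theorem, $w_{f+X}$ is Morse--Smale for almost every such $X$.
\end{proof}

We call $f\in\D^k$ \emph{stable} if it has a neighborhood on which
$\tau(u)$ is constant for every $u\in\F_k$. The next proof uses
Sullivan's coding by expanding sequences \cite{Su}. The resulting map
to the boundary of the group appears in work of B. Deroin \cite{De}.

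\begin{prop}\label{expand}
Let $f\in(\Dw)^k$. Assume that $\Gamma_f$ is minimal, that all point
stabilizers in $\F_k$ are cyclic, and that for every $x$ some word $u$
satisfies $Du(x)>1$. Then $f$ is not stable.
\end{prop}

\begin{proof}
By compactness there is a finite set $S$ of words such that, at each
point, one of them has derivative at least $2$. For a sequence $(v_n)$
in $S$, put $g_n=v_n\cdots v_1$. Call the sequence \emph{admissible for
$x$} if $Dv_n(g_{n-1}(x))\ge2$ for all $n$. In this case $g_ng_l^{-1}$
has length at least $c|n-l|$. So the $g_n^{-1}$ form a quasi-geodesic
in the Cayley tree, with uniform constants. Hence $g_n$ converges to a
reduced word $\xi$ which is infinite to the left, and $g_n$ differs
from a terminal segment of $\xi$ by a left factor of bounded length.
The word $\xi$ depends continuously on the sequence. Along the
trajectory of $\xi$ from $x$, the weights in \eqref{var} decay
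exponentially, and
\begin{equation}\label{limit}
\mathcal L(X):=\lim_{n\to\infty}\frac{\partial_Xg_n(x)}{Dg_n(x)}
=\sum_{i\ge1}\eps_ib_iX_{s_i}(y_i).
\end{equation}

Suppose that $f$ is stable. We first show that $\mathcal L$ is the same
for all sequences admissible for $x$. Fix $X\in E_\sigma^k$ and write
$u_t=u_{f+tX}$. For small $t$ we have $\tau(u_t)=\tau(u_0)$, and hence
$|u_t-u_0|\le2$, for every $u$. Following E. Ghys (see Section 6 of
\cite{Gh}), put $\varphi_t=\sup_uu_t^{-1}\circ u_0$. This map is
nondecreasing, lies within $2$ of the identity, commutes with integer
translations, and satisfies $\varphi_t\circ u_0=u_t\circ\varphi_t$.
Along some sequence of nonzero values $t\to0$, it converges pointwise
to a nondecreasing map $\varphi$ commuting with every $u_0$. By
minimality, $\varphi$ has no interval of constancy and no jump. So
$\varphi$ is a homeomorphism and the convergence is uniform. Replacing
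$\varphi_t$ by $\varphi_t\circ\varphi^{-1}$, we may assume that
$\varphi_t\to\id$ uniformly.

Put $z_n=g_n(x)$ and $e_n=\varphi_t(z_n)-z_n$. Then
\[
e_n=Dv_n(z_{n-1})\,e_{n-1}+t\,\partial_Xv_n(z_{n-1})+O(e_{n-1}^2+t^2).
\]
Since $\sup|e_n|$ is small and $Dv_n(z_{n-1})\ge2$, we get
$\sup|e_n|=O(t)$. Dividing by $Dg_n(x)$ and summing over $n$ gives
$\varphi_t(x)-x=-t\mathcal L(X)+O(t^2)$. Thus $\mathcal L$ does not
depend on the sequence.

Next we show that $\xi$ does not depend on the sequence either. Suppose
that two different words occur, and remove their common terminal
segment. The two remaining trajectories form a bi-infinite reduced path
in the Schreier graph of the orbit of $x$. The difference of the two
series \eqref{limit} is a sum over the steps of this path. It has
positive summable weights, and its signs are given by the directions in
which the edges are crossed. The graph has at most one cycle, because
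the stabilizer of $x$ is cyclic. So the path crosses some edge in one
direction only. An edge is determined by its label and its source, so
the difference is given by a nonzero tuple of finite atomic measures.
This is a contradiction.

Hence $\xi$ is a function of $x$, and it is continuous by compactness
of the set of admissible pairs. The boundary of $\F_k$ is totally
disconnected, so $\xi$ is constant. For each $n$ there are then only
$O(n)$ possible words $g_n$, and at every point one of them has
derivative at least $2^n$. Integration over the circle gives
$2^n=O(n)$, which is absurd.
\end{proof}

Let $\mathcal R\subset\D^k$ be the set of tuples for which all
nontrivial words are Morse--Smale and all point stabilizers in $\F_k$
are cyclic. For two given words, having no common fixed point is an
open condition. So $\mathcal R$ is residual by Theorem \ref{main} and
Proposition \ref{sep}. We use the following result (see the Main
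Theorem of \cite{DKN}).

\begin{thmnonum}[Deroin, Kleptsyn, Navas]
Let $\Gamma\subset\Diff^\omega_+(S^1)$ be a minimal free group of
finite rank at least two. If $Dg(x)\le1$ for all $g\in\Gamma$, then $x$
is fixed by a nontrivial element of $\Gamma$.
\end{thmnonum}

Such a fixed point has multiplier one, so it cannot occur for a tuple
in $\mathcal R$. Proposition \ref{expand} therefore gives the
following.

\begin{lemm}\label{minimal}
If $\D=\Dw$, $f\in\mathcal R$ and $\Gamma_f$ is minimal, then $f$ is
not stable.
\end{lemm}

\begin{proof}[Proof of Theorem \ref{unstable}]
Suppose that $f$ is stable. Then there is a nearby real analytic tuple
$g$ which is stable in $(\Dw)^k$, belongs to $\mathcal R$, and
satisfies $\rho(\Gamma_g)=\rho(\Gamma_f)$. This set is infinite, so
$\Gamma_g$ is minimal by the theorem of \cite{AB} quoted in Section 1.
This contradicts Lemma \ref{minimal}. Hence $f$ is not stable.

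In every convex open neighborhood of $f$, some $\tau(u)$ is therefore
nonconstant. For large $N$, the values of $\tau(u^N)=N\tau(u)$ on this
neighborhood fill an interval of length greater than one. This interval
contains a lift of $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
For $\theta\in\Q/\Z$, let $O_\theta$ be the interior of the set
$\{f\mid\theta\in\rho(\Gamma_f)\}$. By the preceding paragraph and
Lemma \ref{lock}, every tuple which is not stable lies in the closure
of $O_\theta$. The boundary of $O_\theta$ is nowhere dense, so a
generic $f$ lies in $\mathcal R$ and in none of these boundaries. Such
an $f$ satisfies the first assertion. If it is not stable, then
$\rho(\Gamma_f)=\Q/\Z$. If it is stable, then $\rho(\Gamma_f)$ is
finite by the proof of Theorem \ref{unstable}. This gives the second
assertion.

The group $\Gamma_f$ preserves no probability measure. Indeed, such a
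measure would be supported on the finitely many periodic points of
$f_1$, and some stabilizer would have finite index in $\F_k$. Now let
$\D=\Dw$. By the theorems of \cite{Ma} and \cite{AB} quoted in Section
1, $\rho(\Gamma_f)$ is infinite if and only if $\Gamma_f$ is locally
nondiscrete, and in that case $\Gamma_f$ is minimal. Conversely, if
$\Gamma_f$ is minimal, then $f$ is not stable by Lemma \ref{minimal},
and so $\rho(\Gamma_f)=\Q/\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{answer}]
Put $u_1=a_1$, $u_2=a_2$ and $u_{n+2}=[u_n,u_{n+1}]$. These words are
nontrivial in $\F_2$. If $f\in(\Dw)^2$ is close enough to $(\id,\id)$,
then $(u_n)_f$ tends to the identity in the $C^1$-topology on the whole
circle. This is a result of Ghys (see Proposition 2.7 of \cite{Gh93}).
For a generic such $f$, the group $\Gamma_f$ is free, and hence
nondiscrete. By Corollary \ref{generic} and its proof, it has all the
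required properties.
\end{proof}

\begin{rema}
The groups in Corollary \ref{answer} are obtained by a category
argument, and we have no explicit example. Our proofs also use the
freedom to perturb the generators independently. They do not decide
whether Theorem \ref{main} has an analogue for fundamental groups of
closed hyperbolic surfaces.
\end{rema}

\end{document}
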